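# Quasiconvergence and sharp thresholds for reaction–diffusion equations in heterogeneous media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded nonnegative solution of $\rho u_t=\operatorname{div}(A\nabla u)+\rho f(x,u)$ in $\mathbb R^N$, with $f(x,0)=0$ and square-integrable initial datum, approaches the set of steady states. It also becomes nondecreasing in time, up to an error that tends to zero uniformly in space. The dimension is arbitrary, the coefficients are merely measurable, and $f$ is merely Lipschitz in $u$. The proof rests on a one-sided dissipation inequality that remains effective when the energy tends to $-\infty$. We deduce a sharp threshold theorem that needs no translation invariance. We apply it to the threshold question left open by Hamel, Lutscher and Zhang for their two-patch model.

## 1. Introduction

We study
$$\rho(x)u_t=\operatorname{div}(A(x)\nabla u)+\rho(x)f(x,u),\qquad t>0,\ x\in\mathbb R^N,\qquad u(0,\cdot)=u_0. \tag{1}$$
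Throughout, $\rho$ and the symmetric matrix $A$ are measurable, with $\Lambda^{-1}\le\rho\le\Lambda$ and $\Lambda^{-1}I\le A\le\Lambda I$. The reaction $f(x,s)$ is measurable in $x$ and satisfies $f(x,0)=0$. It is Lipschitz in $s$ on bounded intervals, uniformly in $x$. We call $(\rho,A,f)$ the *medium*.

All solutions and steady states of (1) are **bounded, nonnegative** weak solutions. Let $\omega(u)$ be the set of locally uniform limit points of $u(t,\cdot)$ as $t\to\infty$. It is nonempty, compact and connected. The solution is *quasiconvergent* if $\omega(u)$ consists of steady states.

Equation (1) contains the two-patch model of Hamel, Lutscher and Zhang [HLZ]:
$$u_t=d_iu_{xx}+f_i(u)\ \text{ in } I_i,\qquad u(t,0^-)=u(t,0^+),\qquad u_x(t,0^-)=\sigma u_x(t,0^+), \tag{2}$$
where $I_1=(-\infty,0)$ and $I_2=(0,\infty)$. Indeed, take $(\rho,A)=(1/d_1,1)$ on $I_1$ and $(\rho,A)=(\sigma/d_2,\sigma)$ on $I_2$. That paper gives sufficient conditions for extinction, blocking and propagation. It leaves open whether the transition from extinction to propagation is sharp, the obstacle being the lack of translation invariance.

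Two general questions lie behind this one. Does a localized population in a heterogeneous medium settle down? Is its threshold for survival sharp?

### 1.1. Previous results

In a bounded domain, quasiconvergence follows from the decay of the energy. In $\mathbb R^N$ the energy of a spreading solution tends to $-\infty$, and this argument fails. The strongest known results concern the homogeneous equation $u_t=\Delta u+f(u)$.

* For $N=1$, Du and Matano [DM] proved convergence for compactly supported data. Matano and Poláčik [MP] proved quasiconvergence for data vanishing at infinity.
* For $N\ge2$ and compactly supported data, Busca, Jendoubi and Poláčik [BJP] proved convergence of uniformly decaying solutions when $f'(0)<0$. Du and Poláčik [DP] proved convergence of all bounded solutions under smoothness and nondegeneracy conditions on $f$.
* Without compact support, Poláčik [P2] treated radial data with a stable limit at infinity. Restrepo [R] treated $H^1$ data for a class of reactions with a unique nondegenerate ground state.
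* For $N\le2$ and general bounded data, Gallay and Slijepčević [GS] showed that $\omega(u)$ contains at least one steady state.
* For $N\ge3$, Poláčik and Yanagida [PY] constructed positive bounded solutions that vanish at infinity and are not quasiconvergent.

Large-time monotonicity was proved by Grenier and Hamel [GH] for a class of heterogeneous KPP equations.

Sharp thresholds between extinction and propagation were proved by Zlatoš [Z], Du and Matano [DM], and Poláčik [P1] for compactly supported data. Muratov and Zhong [MZ] treated radially decreasing data, and Hu [Hu] treated a nonlocal equation. All these threshold results concern translation-invariant equations.

To my knowledge, no general quasiconvergence theorem covering spreading solutions, and no general sharp threshold theorem, was known for heterogeneous media.

### 1.2. New results

We sometimes assume that the zero state is uniformly stable:

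**(S)** There are $\delta,\kappa>0$ such that $f(x,s)\le-\kappa s$ for $0\le s\le\delta$ and all $x$.

A bounded datum $u_0\ge0$ is *localized* if one of the following holds:

* **(D1)** $u_0\in L^2(\mathbb R^N)$.
* **(D2)** (S) holds and $u_0\le\delta$ outside some ball.

Compactly supported data are localized in every medium.

**Theorem 1.** *Let $u$ be a solution of (1) with localized datum.*

**(a)** *$u$ is quasiconvergent. More precisely, every sequence $t_n\to\infty$ has a subsequence along which $u(t_n+t,x)$ converges to a steady state, locally uniformly in $(t,x)$.*

**(b)** *$u$ is asymptotically nondecreasing, uniformly in space: for every $T>0$,*
$$\lim_{t\to\infty}\ \sup_{x\in\mathbb R^N,\ 0\le s\le T}\big(u(t,x)-u(t+s,x)\big)=0 .$$

**(c)** *If $u_0\in H^1$ and $L$ is a Lipschitz constant of $f$ on $[0,\sup u]$, then*
$$\int_0^\infty\!\!\int_{\mathbb R^N}\rho\,(u_t)_-^2\,dx\,dt\le\frac12\int_{\mathbb R^N}\big(A\nabla u_0\cdot\nabla u_0+L\rho u_0^2\big)\,dx .$$

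Under (D1) there is no structural or nondegeneracy condition on $f$. In this generality the theorem is, to my knowledge, new even for $u_t=\Delta u+f(u)$ with $N\ge2$.

By [PY], "localized" cannot be weakened to "vanishing at infinity". Convergence to a single steady state should not be expected in general, since for $x$-dependent $f$ it fails already in bounded domains [PS].

For the next results we assume:

**(R)** $f$ is $C^1$ in $s$, and $f_s(x,\cdot)$ is uniformly continuous on bounded intervals, uniformly in $x$.

For a bounded function $q$, put
$$Q[q](\varphi)=\int\big(A\nabla\varphi\cdot\nabla\varphi-\rho q\varphi^2\big)\,dx,\qquad Q_W=Q[f_s(\cdot,W)] .$$
A steady state $W$ is *stable* if $Q_W\ge0$ on $C_c^\infty(\mathbb R^N)$, and *unstable* otherwise. A family $(u_0^\lambda)_{\lambda>0}$ is *strictly increasing* if $\lambda<\lambda'$ implies $u_0^\lambda\le u_0^{\lambda'}$, with strict inequality on a set of positive measure.

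**Theorem 2.** *Assume (R). Let $u^\lambda$ be uniformly bounded solutions whose data are localized and strictly increasing. For all but countably many $\lambda$, the set $\omega(u^\lambda)$ contains a stable steady state.*

In particular, if the set of steady states is totally disconnected, every $u^\lambda$ converges, and the limit is stable for all but countably many $\lambda$.

A solution may survive by moving off to infinity, so the threshold theorem must take the medium at infinity into account. Say that a sequence of media *converges* if $\rho$, $A$ and each $f_s(\cdot,s)$ converge in $L^1_{\rm loc}$. We assume:

**(C)** Every sequence of translates of the medium has a convergent subsequence.

Given (R), this holds for uniformly continuous media, for periodic measurable media, and for (2).

Let $\Omega(u)$ be the set of pairs $(\mathsf e,U)$ obtained as follows. For some $t_n\to\infty$ and $y_n\in\mathbb R^N$, the translates of the medium by $y_n$ converge to $\mathsf e$, and $u(t_n+t,y_n+x)\to U(t,x)$ locally uniformly.

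We say that $u$ *goes extinct* if $\|u(t)\|_\infty\to0$. We say that $u$ is *established* if there are $(\mathsf e,U)\in\Omega(u)$ and a stable steady state $W\not\equiv0$ of $\mathsf e$ with $U(0,\cdot)\ge W$. In a heterogeneous medium this is the appropriate opposite of extinction, because a growing solution can be stopped by a stable blocked state.

**Theorem 3 (sharp threshold).** *Assume (S), (R) and (C). Let $u,v$ be solutions with distinct localized data $u_0\le v_0$. Then $u$ goes extinct or $v$ is established.*

*Consequently, for solutions $u^\lambda$ with strictly increasing localized data, there is $\lambda^*\in[0,\infty]$ such that $u^\lambda$ goes extinct for $\lambda<\lambda^*$ and is established for $\lambda>\lambda^*$.*

When the stable states can be identified, "established" becomes "propagates". We give two instances.

Call $g\in C^1$ *bistable* if it has zeros $0<\theta<K$ with $g'(0)<0$, $g'(\theta)>0$ and $g'(K)<0$, is positive on $(\theta,K)$, and is negative on $(0,\theta)\cup(K,\infty)$.

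**Corollary 4.** *Let $\mathcal F$ be a set of bistable functions with $K=1$ that is compact in $C^1([0,1])$. Suppose that on $[0,1]$ they all lie above one bistable $g_0$ with $K=1$ and $\int_0^1g_0>0$. There is $\varepsilon>0$ with the following property.*

*Let $f(x,\cdot)\in\mathcal F$ and $\|f(x,\cdot)-f(y,\cdot)\|_{C^1([0,1])}\le\varepsilon|x-y|$ for all $x,y$. Let $u,v$ solve $u_t=\Delta u+f(x,u)$ in $\mathbb R^N$, with distinct data $0\le u_0\le v_0\le1$ that tend to $0$ at infinity. Then $u\to0$ uniformly, or $v\to1$ locally uniformly.*

This includes the homogeneous bistable equation in every dimension, with no condition on the symmetry, support or decay rate of the data.

For the two-patch model we use the setting of [HLZ]. The data are continuous, nonnegative and compactly supported. Each $f_i$ is bistable or of KPP type, with carrying capacity $K_i$. A bistable patch has a front speed $c_i$, which has the sign of $\int_0^{K_i}f_i$. For a bistable patch $i$ we say that:

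* $u$ is *blocked* if $\sup_{t\ge0}u(t,x)\to0$ as $|x|\to\infty$ in $I_i$;
* $u$ *forms plateaus* if there are $t_n\to\infty$ and intervals $J_n\subset I_i$ with $|J_n|\to\infty$ and $\liminf_n\inf_{J_n}u(t_n,\cdot)\ge K_i$;
* $u$ *invades* if $c_i>0$ and, for each $c\in(0,c_i)$,
$$\sup\{|u(t,x)-K_i|:\ x\in I_i,\ \ell\le|x|\le ct\}\to0\quad\text{as }\ell\to\infty .$$

**Theorem 5.** *Every such solution of (2) is quasiconvergent. Moreover:*

**(a)** *Let both patches be bistable, and let $(u_0^\lambda)$ be strictly increasing. There is $\lambda^*\in[0,\infty]$ such that $u^\lambda$ goes extinct for $\lambda<\lambda^*$, and forms plateaus in a patch with $c_i\ge0$ for $\lambda>\lambda^*$. If $c_1c_2\neq0$, then for $\lambda>\lambda^*$ the solution invades one patch, and in the other patch it either invades or is blocked.*

**(b)** *Let patch 1 be KPP and patch 2 be bistable with $c_2\ne0$. Then every solution either invades patch 2 or is blocked there. Along an increasing family, these outcomes are separated by a single parameter value.*

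Part (a) answers the question in [HLZ] affirmatively for all $d_1,d_2,\sigma$ and all unbalanced bistable reactions. If a patch is exactly balanced, we still obtain a sharp threshold, with plateau formation in place of invasion.

## 2. The one-sided dissipation inequality

The idea is to compare $u$ with its *future minimum*
$$m(t,x)=\inf_{s\ge t}u(s,x),$$
which is nondecreasing in $t$. The energies of $u$ and $m$ may both diverge. We show that their difference controls the dissipation of $u-m$.

The argument is abstract. Let $(X,\mu)$ be a $\sigma$-finite measure space and $H=L^2(X,\mu)$. Let $a$ be a closed, symmetric, nonnegative bilinear form with dense domain $\mathcal V\subset H$, and write $a(v)=a(v,v)$. Assume that
$$v\in\mathcal V\ \Longrightarrow\ |v|\in\mathcal V\ \text{ and }\ a(|v|)\le a(v). \tag{3}$$
Every symmetric Dirichlet form has this property. The setting therefore includes arbitrary domains with Neumann or Dirichlet conditions, graphs, and symmetric nonlocal diffusion. Let $f(x,\cdot)$ be $L$-Lipschitz on $\mathbb R$, with $f(x,0)=0$.

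**Theorem 6.** *Let $h\in L^2(0,\infty;H)$. Let $u\ge0$ belong to $C([0,T];\mathcal V)\cap H^1(0,T;H)$ for every $T$, and suppose that for a.e. $t$*
$$\langle u_t,\varphi\rangle+a(u,\varphi)=\langle f(\cdot,u)+h,\varphi\rangle\qquad\text{for all }\varphi\in\mathcal V .$$
*Put $r=u-m$ and $D(v)=\frac12a(v)+\frac L2\|v\|^2$. Then $r\in H^1(0,T;H)$ for every $T$, and*
$$\int_0^\infty\|r_t\|^2\,dt\le 2D(u(0))+\int_0^\infty\|h\|^2\,dt .$$
*If $h=0$, the right side can be replaced by $D(u(0))$.*

Here we use the representative of $u$ that is locally absolutely continuous in $t$ for a.e. $x$.

*Proof.* Let $F(x,s)=\int_0^sf(x,s')\,ds'$ and $E(v)=\frac12a(v)-\int F(x,v)\,d\mu$.

**Step 1: two properties of the energy.** By the parallelogram law and (3),
$$a(v\vee w)+a(v\wedge w)=\tfrac12a(v+w)+\tfrac12a(|v-w|)\le a(v)+a(w).$$
This gives the classical submodularity inequality, familiar from Aubry–Mather theory:
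$$E(v\vee w)+E(v\wedge w)\le E(v)+E(w). \tag{4}$$
Put $g=u_t-h$. The equation and the Lipschitz bound give, for a.e. $t$ and all $\varphi\in\mathcal V$,
$$E(u(t)+\varphi)\ge E(u(t))-\langle g(t),\varphi\rangle-\tfrac L2\|\varphi\|^2 . \tag{5}$$

**Step 2: a discrete future minimum.** Fix $T>0$ and let $\tau=T/n$, with $n\ge2$ an integer. For $0\le t<T$ define
$$m^\tau(t)=\min\{u(t+j\tau):\ j=0,1,2,\dots,\ \ t+j\tau<T\}\in\mathcal V .$$
For $0\le t<T-\tau$ put
$$\xi(t)=u(t+\tau)-u(t),\qquad \eta(t)=m^\tau(t+\tau)-m^\tau(t).$$
Since $m^\tau(t)=u(t)\wedge m^\tau(t+\tau)$, we have $\eta(t)=(m^\tau(t+\tau)-u(t))_+$. Therefore
$$0\le\eta\le\xi_+,\qquad u(t)\vee m^\tau(t+\tau)=u(t)+\eta(t). \tag{6}$$
Apply (4) to $u(t)$ and $m^\tau(t+\tau)$, and then use (5) and (6). For a.e. $t$,
$$E(m^\tau(t+\tau))-E(m^\tau(t))\ge E(u(t)+\eta(t))-E(u(t))\ge-\langle g(t),\eta(t)\rangle-\tfrac L2\|\xi(t)\|^2 .$$
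Inequality (5) at time $t+\tau$, with $\varphi=-\xi(t)$, gives
$$E(u(t))-E(u(t+\tau))\ge\langle g(t+\tau),\xi(t)\rangle-\tfrac L2\|\xi(t)\|^2 .$$
Add these two inequalities and write $G(t)=E(u(t))-E(m^\tau(t))$. We obtain
$$G(t)-G(t+\tau)\ge\langle g(t+\tau),\xi(t)\rangle-\langle g(t),\eta(t)\rangle-L\|\xi(t)\|^2 . \tag{7}$$

On $[T-\tau,T)$ we have $m^\tau=u$, so $G=0$ there. Moreover, $0\le m^\tau\le u$ implies $F(x,m^\tau)-F(x,u)\le Lu^2/2$. Hence $G(t)\le D(u(t))$ for every $t$.

Sum (7) over $t=\vartheta+j\tau$ for $0\le j\le n-2$, and average over $\vartheta\in(0,\tau)$. This yields
$$\int_0^{T-\tau}\Big[\Big\langle g(t+\tau),\frac\xi\tau\Big\rangle-\Big\langle g(t),\frac\eta\tau\Big\rangle-L\tau\Big\|\frac\xi\tau\Big\|^2\Big]dt\le\frac1\tau\int_0^\tau D(u(\vartheta))\,d\vartheta . \tag{8}$$

**Step 3: passage to the limit.** Extend $\xi$ and $\eta$ by zero to $(0,T)$, and let $n\to\infty$. Then $\xi/\tau\to u_t$ and $g(\cdot+\tau)\to g$ strongly in $L^2(0,T;H)$. By (6), a subsequence of $\eta/\tau$ converges weakly to some $p$ with $0\le p\le(u_t)_+$.

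By continuity in time, $m^\tau$ converges a.e. to $m_T(t,x)=\min_{t\le s\le T}u(s,x)$. The convergence also holds in $L^2(0,T;H)$, because $0\le m^\tau\le u$. Since $\eta/\tau$ is a difference quotient of $m^\tau$, we conclude that $p=\partial_tm_T$.

Thus (8) becomes
$$\int_0^T\langle u_t-h,\ u_t-p\rangle\,dt\le D(u(0)).$$
The bounds on $p$ give $p(u_t-p)\ge0$, and hence $u_t(u_t-p)\ge(u_t-p)^2$. For $r_T=u-m_T$ we obtain
$$\int_0^T\|\partial_tr_T\|^2\,dt\le D(u(0))+\int_0^T\langle h,\partial_tr_T\rangle\,dt .$$
This gives both asserted bounds for $r_T$, using Young's inequality when $h\ne0$.

As $T\to\infty$, dominated convergence gives $r_T\to r$ in $L^2(0,T_0;H)$ for each $T_0$. Weak lower semicontinuity completes the proof. ∎

## 3. Proof of Theorem 1

### 3.1. Standard facts

Let $d\mu=\rho\,dx$ and $a(v)=\int A\nabla v\cdot\nabla v\,dx$ on $\mathcal V=H^1(\mathbb R^N)$. Let $P_t$ be the associated semigroup. Consider solutions with values in $[0,M]$, and let $L$ be a Lipschitz constant of $f$ on this interval. When applying Theorem 6, we modify $f$ outside $[0,M]$ to make it globally $L$-Lipschitz.

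By [Ar, SC], the kernel of $P_t$ with respect to $\mu$ satisfies
$$C^{-1}t^{-N/2}e^{-C|x-y|^2/t}\le p_t(x,y)\le Ct^{-N/2}e^{-|x-y|^2/(Ct)} . \tag{9}$$
By the De Giorgi–Nash–Moser theory, solutions are uniformly Hölder continuous on $[1,\infty)\times\mathbb R^N$. The constants depend only on $N,\Lambda,L,M$.

The comparison principle holds. If $u(s)\le v(s)$, then $w=v-u$ satisfies
$$e^{-L(t-s)}P_{t-s}w(s)\le w(t)\le e^{L(t-s)}P_{t-s}w(s)\qquad(t>s). \tag{10}$$
In particular, distinct ordered data give strictly ordered solutions. Under (S), comparison also gives
$$u(s,\cdot)\le\delta\ \Longrightarrow\ u(t,\cdot)\le\delta e^{-\kappa(t-s)}\qquad(t\ge s). \tag{11}$$

Finally, we use $L^2$ maximal regularity for self-adjoint operators. A solution of the linear equation with $L^2$ datum and source in $L^2(0,T;L^2)$ belongs to $C([1,T];H^1)\cap H^1(1,T;L^2)$. If the datum is in $H^1$, this holds from time $0$.

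### 3.2. The proof

Part (c) follows directly from Theorem 6, because $m_t\ge0$ implies $(u_t)_-\le|r_t|$.

For (a) and (b), we first establish a decomposition, valid for $t\ge1$:
$$u=m+r+z,\qquad m\text{ bounded and nondecreasing in }t,\qquad \int_1^\infty\|r_t\|^2dt<\infty,\qquad\|z(t)\|_\infty\to0 . \tag{12}$$

In case (D1), take $z=0$ and apply Theorem 6 from time $1$.

In case (D2), let $z$ be the solution with datum $\min(u_0,\delta)$. Then $0\le z\le\delta e^{-\kappa t}$ by (11). The function $\tilde u=u-z\ge0$ has compactly supported datum. By (9) and (10),
$$\tilde u(t,x)\le Ce^{Lt}e^{-|x|^2/(Ct)}\qquad(t\ge1).$$
It solves (1) with $f(x,\tilde u)$ replaced by $f(x,\tilde u)+h$, where
$$h=f(x,u)-f(x,z)-f(x,\tilde u),\qquad |h|\le2L\min(z,\tilde u).$$
For $0<\beta<1$ and $t\ge1$,
$$\|h(t)\|^2\le4L^2\int z^{2-\beta}\tilde u^{\beta}\,d\mu\le C_\beta\,t^{N/2}e^{-(2-\beta)\kappa t+\beta Lt}.$$
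This is integrable in $t$ when $\beta$ is small. Theorem 6, applied to $\tilde u$ from time $1$, gives (12).

*Proof of (a).* For a.e. $x$, the function $m(\cdot,x)$ has a finite limit and $r_t(\cdot,x)\in L^2(1,\infty)$. For such $x$, (12) gives
$$u(t+s,x)-u(t,x)\to0\quad\text{as }t\to\infty,\ \text{ for every }s .$$
Along a subsequence, $u(t_n+t,x)$ converges locally uniformly to a continuous entire solution $U$. It satisfies $U(s,x)=U(0,x)$ for a.e. $x$, hence for all $x$. So $U$ is a steady state.

*Proof of (b).* Write $\tilde u=u-z=m+r$. For $0\le s\le T$,
$$\big\|(\tilde u(t)-\tilde u(t+s))_+\big\|^2\le\|r(t)-r(t+s)\|^2\le T\int_t^\infty\|r_t\|^2\longrightarrow0 .$$
The functions $(\tilde u(t)-\tilde u(t+s))_+$ are uniformly Hölder continuous on $\mathbb R^N$. Their convergence to zero in $L^2$ therefore implies uniform convergence. Since $z\to0$ uniformly, (b) follows. ∎

## 4. Ordered solutions

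Assume (R) throughout this section. Let $u\le v$ be solutions with distinct data. Their difference $w=v-u$ is positive for $t>0$ and solves
$$\rho w_t=\operatorname{div}(A\nabla w)+\rho qw,\qquad q=\int_0^1f_s(x,u+\vartheta w)\,d\vartheta .$$

Let $\varphi\in C_c^\infty$ with $\int\varphi^2d\mu=1$. We use the classical test function $\varphi^2/w$, which is justified by Steklov averaging. Picone's inequality $A\nabla w\cdot\nabla(\varphi^2/w)\le A\nabla\varphi\cdot\nabla\varphi$ gives, for $t>0$,
$$\int\varphi^2\log w(t+T)\,d\mu\ge\int\varphi^2\log w(t)\,d\mu-\int_t^{t+T}Q[q(s)](\varphi)\,ds . \tag{13}$$

**Lemma 7.** *Suppose in addition that $\operatorname{supp}\varphi\subset B_R(y)$, that $|\varphi|\le\Gamma$, and that $Q[q(s)](\varphi)\le-\gamma$ for $t\le s\le t+T$. Then, whenever $|y'-y|\le R$,*
$$\inf_{B_R(y')}w(t+T+1)\ge k_0e^{\gamma T}\inf_{B_R(y)}w(t).$$
*The constant $k_0>0$ depends only on $R,\Gamma,N,\Lambda,L$.*

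*Proof.* By Jensen's inequality and (13),
$$\Gamma^2\int_{B_R(y)}w(t+T)\,d\mu\ge\int\varphi^2w(t+T)\,d\mu\ge e^{\gamma T}\inf_{B_R(y)}w(t).$$
Now apply the lower bounds in (9) and (10) over one unit of time. ∎

The next lemma is standard. We include the proof for completeness.

**Lemma 8.**

(i) *If a solution is nondecreasing in time and not stationary, its limit as $t\to\infty$ is a nonzero stable steady state.*

(ii) *Let $U\le V$ be distinct steady states, with $U$ unstable. Then there is a stable steady state $W$ with $U<W\le V$.*

*Proof.* (i) The limit $W$ is a steady state, and it lies strictly above the solution for large $t$. In particular $W\not\equiv0$. Apply (13) to the difference $w$ between $W$ and the solution. Here $q(t)\to f_s(\cdot,W)$ locally uniformly. If $Q_W(\varphi)<0$ for some $\varphi$, then $\int\varphi^2\log w(t)\,d\mu\to+\infty$. This is impossible because $w$ is bounded.

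(ii) On a large ball, $Q_U$ has a principal Dirichlet eigenvalue $-\gamma<0$ with respect to $L^2(\mu)$. Let $\psi\ge0$ be a corresponding eigenfunction, which is bounded, and extend it by zero. For small $\varepsilon>0$, (R) gives
$$f(x,U+\varepsilon\psi)-f(x,U)\ge(f_s(x,U)-\gamma)\,\varepsilon\psi .$$
So $U+\varepsilon\psi$ is a stationary weak subsolution in $\mathbb R^N$. It lies below $V$ for small $\varepsilon$, since $V-U$ is continuous and positive by (10).

The solution with datum $U+\varepsilon\psi$ is therefore nondecreasing and converges to a steady state $W\le V$. By (10), $W>U$ everywhere. Since $\psi$ has compact support, $W\neq U+\varepsilon\psi$, so this solution is not stationary. Part (i) shows that $W$ is stable. ∎

### 4.1. Proof of Theorem 2

The final counting argument is in the spirit of Hirsch [Hi]. Let $M$ bound all the solutions. Fix $\lambda$ such that every element of $\omega(u^\lambda)$ is unstable, and write $u=u^\lambda$.

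Since $\omega(u)$ is compact, there are $\gamma>0$ and finitely many normalized test functions $\varphi_j$ such that
$$\min_jQ_U(\varphi_j)\le-3\gamma\qquad\text{for all }U\in\omega(u).$$
They are supported in one ball $B_R(0)$ and bounded by one constant $\Gamma$. Choose $T$ with $k_0e^{\gamma T}\ge2$.

By Theorem 1(a), there is $t_0\ge1$ such that for each $t\ge t_0$ some $j$ satisfies
$$Q[f_s(\cdot,u(s))](\varphi_j)\le-2\gamma\qquad\text{for all }s\in[t,t+T].$$
Choose $\varepsilon>0$ such that $|f_s(x,s)-f_s(x,s')|\le\gamma$ whenever $s,s'\in[0,M]$ and $|s-s'|\le\varepsilon$.

Let $\lambda'>\lambda$, $w=u^{\lambda'}-u$ and $\alpha(t)=\inf_{B_R(0)}w(t)$. For $t\ge t_0$ there are two cases.

* If $w\le\varepsilon$ on $[t,t+T]\times B_R(0)$, Lemma 7 gives $\alpha(t+T+1)\ge2\alpha(t)$.
* Otherwise, by Hölder continuity, $w\ge\varepsilon/2$ at some time in $[t,t+T]$ on a ball of fixed radius centered in $B_R(0)$. Then (9) and (10) give $\alpha(t+T+1)\ge b(\lambda)$, where $b(\lambda)>0$ is independent of $t$ and $\lambda'$.

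Hence $\alpha(t+T+1)\ge\min\{2\alpha(t),b(\lambda)\}$. Since $\alpha$ is positive and continuous, iteration gives
$$\liminf_{t\to\infty}\big(u^{\lambda'}(t,0)-u^\lambda(t,0)\big)\ge b(\lambda)\qquad\text{for every }\lambda'>\lambda .$$

If $\lambda_1<\dots<\lambda_n$ are such parameters with $b(\lambda_i)\ge1/k$, then $(n-1)/k\le M$. So there are finitely many of them for each $k$, and countably many in total. ∎

### 4.2. Proof of Theorem 3

As in [P1], we show that the difference of two ordered threshold solutions would grow without bound. Here the unstable part of the solution may wander through space. Theorem 1(b) will show that it moves slowly enough to be followed.

By (C), the Hölder estimate and local energy estimates, every sequence $(t_n,y_n)$ with $t_n\to\infty$ has a subsequence that defines an element $(\mathsf e,U)$ of $\Omega(u)$. The function $U$ is an entire solution in the medium $\mathsf e$, which satisfies the same structural bounds as the original medium. The set $\Omega(u)$ is compact and invariant under translations. The same statements hold for $v$.

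Suppose that $u$ does not go extinct and that $v$ is not established. Since $u\le v$, the solution $u$ is not established either.

**Step 1: all limits are stationary.** Let $(\mathsf e,U)$ belong to $\Omega(u)$ or $\Omega(v)$. By Theorem 1(b), $U$ is nondecreasing in time. If it were not stationary, then by Lemma 8(i) it would converge to a nonzero stable steady state. That state belongs to the same limit set, which contradicts our assumption. Thus $U$ is stationary. For the same reason, $U$ is unstable unless $U\equiv0$.

It follows by compactness that, for every $T$,
$$\sup_{x}|u(t+T,x)-u(t,x)|\to0\qquad\text{as }t\to\infty . \tag{14}$$

**Step 2: $u$ and $v$ have the same limit whenever that of $u$ is nonzero.** Let $U$ and $V$ be limits of $u$ and $v$ along the same sequence $(t_n,y_n)$, with $U\not\equiv0$. If $V\ne U$, Lemma 8(ii) gives a positive stable steady state below $V$. Then $v$ is established, a contradiction. Hence $V=U$.

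**Step 3: uniform instability.** The set
$$\mathcal K=\{(\mathsf e,U)\in\Omega(u):U(0,0)\ge\delta\}$$
is compact and consists of unstable steady states. For fixed $\varphi$, the Rayleigh quotient $Q_U(\varphi)/\int\rho\varphi^2dx$, computed in $\mathsf e$, is continuous in $(\mathsf e,U)$. So there are $\gamma>0$ and finitely many $\varphi_j\in C_c^\infty(B_R(0))$ such that, at each point of $\mathcal K$, one of their quotients is at most $-2\gamma$.

Let $\varphi_{j,y}$ be the translate $\varphi_j(\cdot-y)$, normalized in $L^2(\mu)$. These functions are bounded by one constant $\Gamma$. We claim that, for every $T$ and all sufficiently large $t$,
$$u(t,y)\ge\delta\ \Longrightarrow\ \text{for some }j,\quad Q[q(s)](\varphi_{j,y})\le-\gamma\ \text{ for all }s\in[t,t+T]. \tag{15}$$
Otherwise, take counterexamples $(t_n,y_n)$ with $t_n\to\infty$, and pass to a limit $(\mathsf e,U)\in\mathcal K$. By Step 2, the translates of $v$ also converge to $U$. Hence $q(t_n+s,y_n+\cdot)$ converges in $L^1_{\rm loc}$ to the potential $f_s(\cdot,U)$ of the medium $\mathsf e$, uniformly for $s\in[0,T]$. This contradicts the choice of the $\varphi_j$.

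**Step 4: the set $\{u\ge\delta/2\}$ stays near the set $\{u\ge\delta\}$.** After increasing $R$, we have for all large $t$
$$u(t,y)\ge\delta/2\ \Longrightarrow\ u(t,y')\ge\delta\ \text{ for some }y'\text{ with }|y'-y|\le R. \tag{16}$$
If this failed for every $R$, we would obtain a limiting steady state with $U\le\delta$ everywhere and $U\ge\delta/2$ at the origin. This contradicts (11).

**Step 5: conclusion.** The constants $R,\Gamma,\gamma$ are now fixed. Choose $T$ with $k_0e^{\gamma T}\ge2$. Then choose $t_0\ge1$ so that, for all $t\ge t_0$, statements (15) and (16) hold and
$$\|u(t+T+1)-u(t)\|_\infty\le\delta/2 .$$
The last condition can be met by (14). Put $t_k=t_0+k(T+1)$.

Fix $n$. Since $u$ does not go extinct, (11) provides $y_n$ with $u(t_n,y_n)\ge\delta$. Then $u(t_{n-1},y_n)\ge\delta/2$, so (16) applies at time $t_{n-1}$. Continuing backwards, we find $y_{n-1},\dots,y_0$ with
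$$u(t_k,y_k)\ge\delta,\qquad |y_{k+1}-y_k|\le R .$$
By (15) and Lemma 7,
$$\sup v\ \ge\ \inf_{B_R(y_n)}w(t_n)\ \ge\ 2^n\inf_{B_R(y_0)}w(t_0). \tag{17}$$

The point $y_0$ depends on $n$, but it lies in the set $\{u(t_0,\cdot)\ge\delta\}$, which is bounded. Indeed, in the notation of Section 3.2, $\tilde u(t_0,\cdot)$ vanishes at infinity and $z(t_0,\cdot)\le\delta e^{-\kappa t_0}<\delta$.

Since $w(t_0,\cdot)$ is continuous and positive, the last infimum in (17) has a positive lower bound independent of $n$. Letting $n\to\infty$ gives a contradiction. This proves the first assertion.

For a family, let $\lambda^*$ be the supremum of the parameters that lead to extinction, with $\sup\emptyset=0$. Comparison gives extinction for $\lambda<\lambda^*$. For $\lambda>\lambda^*$, apply the first assertion to $u^{\lambda'}$ and $u^\lambda$ with $\lambda^*<\lambda'<\lambda$. ∎

## 5. Applications

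**Lemma 9.** *Let $W$ be a stable steady state on $\mathbb R$, either of a homogeneous bistable equation or of (2) with two bistable patches. If $W\not\equiv0$, then at one end of $\mathbb R$ it tends to the carrying capacity of that end. In the homogeneous case, $W$ is monotone.*

*Proof.* We begin with an observation. Let $J\ne\mathbb R$ be an open interval containing no interface point, and suppose that $W'|_J\in H_0^1(J)$. Then $W$ is constant on $J$.

To see this, put $\varphi=W'\mathbf 1_J\in H^1(\mathbb R)$. Differentiating the equation in $J$ gives $Q_W(\varphi)=0$. Since $Q_W\ge0$, the function $\varphi$ is a minimizer, so it solves the linearized equation on all of $\mathbb R$. It vanishes on a half-line, hence everywhere.

Consequently, in each patch $W'$ either vanishes identically or has at most one zero. So $W$ has limits at $\pm\infty$, and they are zeros of the corresponding reactions. Stability excludes the middle zeros, where $f_i'>0$. The other zeros are saddle points of the stationary equation, so $W'$ and $W''$ decay exponentially.

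Suppose that $W'(x_0)=0$. One of the two open half-lines bounded by $x_0$ contains no interface point. By the observation, $W$ is constant on it. In the homogeneous case $W$ is then constant everywhere, which proves monotonicity.

Finally, suppose that $W(\pm\infty)=0$. At a maximum point $x_0$ we have $W'(x_0^\pm)=0$. This is also true at the interface, where the one-sided derivatives have the same sign. So $W$ equals its maximum on a half-line, and $W\equiv0$. ∎

We will also use the following fact. If $g$ is bistable and $\int_0^Kg>0$, a primitive of $g$ takes three different values at $0,\theta,K$. By the first integral, **every bounded monotone steady state of the homogeneous equation on $\mathbb R$ is then constant.**

### 5.1. Proof of Corollary 4

Extend the reactions from $[0,1]$ to $\mathbb R$ as $C^1$ functions that are affine outside $[0,1]$. We use the following case of a theorem of Liu, Wang, Wei and Wu [LWWW, Theorem 1.4].

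> Suppose that $g\in C^1$ has finitely many zeros, all nondegenerate, and that $W''+g(W)=0$ has no bounded nonconstant stable solution on $\mathbb R$. Then every bounded stable solution of $\Delta W+g(W)=0$ in $\mathbb R^N$ is constant.

For $g\in\mathcal F$, all bounded steady states take values in $[0,1]$. By Lemma 9 and the fact following it, the theorem applies. So the only stable steady states for $g$ are $0$ and $1$.

By compactness of $\mathcal F$, there are $\delta\in(0,1/2)$ and $\kappa>0$ such that every $g\in\mathcal F$ satisfies
$$g(s)\le-\kappa s\ \text{ on }[0,\delta],\qquad g(s)\ge\kappa(1-s)\ \text{ on }[1-\delta,1].$$
Hence, in any of the media considered, a steady state with values in $[0,1]$ other than $0$ and $1$ takes a value in $[\delta,1-\delta]$.

We claim that no such steady state is stable when $\varepsilon$ is small. Otherwise, take examples with $\varepsilon_n\to0$, and center each at a point where its value lies in $[\delta,1-\delta]$. A subsequence converges to a stable steady state $W$ for a single $g\in\mathcal F$, with $W(0)\in[\delta,1-\delta]$. This is a contradiction.

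Fix such an $\varepsilon$. Conditions (S), (R) and (C) hold, the data satisfy (D2), and all limit media satisfy the hypotheses of the corollary. If $u$ does not go extinct, Theorem 3 shows that $v$ is established, necessarily with $W\equiv1$.

Thus, at suitable times, $v$ is arbitrarily close to $1$ on arbitrarily large balls. By Aronson and Weinberger [AW], the solution with reaction $g_0$ and such a datum tends to $1$ locally uniformly. By comparison, so does $v$. ∎

### 5.2. Proof of Theorem 5

Solutions of (2) are bounded by $\max(K_1,K_2,\|u_0\|_\infty)$ and are weak solutions of (1). Quasiconvergence therefore follows from Theorem 1.

We use three results of [HLZ], exchanging the patches by $x\mapsto-x$ when necessary.

* **(P1)** Let $c_i>0$, let $\theta_i$ be the middle zero of $f_i$, and let $\eta>0$. If $u_0\ge\theta_i+\eta$ on a sufficiently long interval in $I_i$, then $u$ approaches a traveling front of speed $c_i$ connecting $K_i$ to $0$, as $t$ and $|x|$ tend to infinity in $I_i$ (Theorems 2.12 and 2.17(i)).
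* **(P2)** If $c_i<0$, every solution is blocked in patch $i$ (Theorems 2.11(i) and 2.16).
* **(P3)** If patch 1 is KPP, patch 2 is bistable and $u_0\not\equiv0$, then $\liminf_{t\to\infty}u(t,0)>0$ (Theorem 2.7).

Suppose that $u$ forms plateaus in patch $i$. Then $c_i\ge0$ by (P2). If $c_i>0$, then $u$ invades patch $i$. Indeed, the lower bound follows from (P1) and comparison. The upper bound holds because every bounded entire solution of the homogeneous equation is at most $K_i$.

**Lemma 10.** *Let patch 2 be bistable with $c_2\neq0$, and suppose that $\inf_{t\ge1}u(t,0)>0$. Then $u$ either invades patch 2 or is blocked there.*

*Proof.* Suppose that $u$ is not blocked, so that $c_2>0$ by (P2). We combine Theorem 1(b) with a reflection argument of the kind used in [DM].

Choose $0<\varepsilon<\min\{\theta_2,\inf_{t\ge1}u(t,0)\}$ so small that the set
$$Z=\{(t,x):t\ge0,\ x\ge0,\ u(t,x)\ge\varepsilon\}$$
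is unbounded in $x$. By (9) and (10), $Z\cap\{t\le n\}$ is compact. Let $(t_n,X_n)$ be a point of this set with maximal $x$-coordinate. Then $X_n\to\infty$, $t_n\to\infty$, and
$$u(t_n,X_n)=\varepsilon,\qquad u\le\varepsilon\ \text{ on }[0,t_n]\times[X_n,\infty).$$

For $0<t\le1$ and large $x$, (9) and (10) give
$$u(t,x)\le Ct^{-1/2}e^{-x^2/(Ct)}\le C^{-1}t^{-1/2}e^{-C/t}\le u(t,0).$$
Consequently, for large $n$ and every $\zeta\ge X_n/2$, we have $u(t,2\zeta)\le u(t,0)$ for $0\le t\le t_n$. We also have $u_0=0$ on $[\zeta,\infty)$.

The function $u(t,2\zeta-x)-u(t,x)$ solves a linear parabolic equation in $(0,t_n]\times(\zeta,2\zeta)$. It is nonnegative on the parabolic boundary, hence everywhere, and it vanishes at $x=\zeta$. Therefore $u_x(t_n,\zeta)\le0$ for all $\zeta\ge X_n/2$.

Let $U$ be a subsequential limit of $u(t_n+t,X_n+x)$. It is an entire solution of the homogeneous equation of patch 2. The profile $U(0,\cdot)$ is nonincreasing, and $U(0,0)=\varepsilon$. Monotone steady states are constant and $f_2(\varepsilon)\neq0$, so $U$ is not stationary.

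By Theorem 1(b), $U$ is nondecreasing in time. By Lemmas 8(i) and 9, it converges to $K_2$. Hence $u$ forms plateaus in patch 2, and so invades it. ∎

*Proof of (a).* Conditions (S), (R) and (C) hold, so Theorem 3 provides $\lambda^*$. Let $\lambda>\lambda^*$. Then some limit of $u^\lambda(t_n,y_n+\cdot)$ lies above a nonzero stable steady state $W$ of the limit medium.

Pass to a subsequence along which $y_n$ converges in $[-\infty,\infty]$. The limit medium is then a translate of (2), or the homogeneous medium of the patch into which $y_n$ escapes. By Lemma 9, $W$ tends to the corresponding $K_i$ at one end. Hence $u^\lambda$ forms plateaus in patch $i$, and $c_i\ge0$.

If $c_1c_2\ne0$, then $c_i>0$ and patch $i$ is invaded. By (9) and (10), this implies $\inf_{t\ge1}u^\lambda(t,0)>0$. Lemma 10 now applies to the other patch.

*Proof of (b).* The zero solution is blocked. For every other solution, the dichotomy follows from (P3) and Lemma 10. By comparison, blocking passes to smaller data and invasion passes to larger data. Hence a single parameter value separates the two outcomes. ∎
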